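\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theor}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rems}[lem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Dd}{\mathbb D}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Tc}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\mathrm d_{\mathrm{BL}}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1:} #2\\}

\title[Mean-field limits for singular forces of either sign]{Mean-field limits for singular forces of either sign:\\ super-Coulomb interactions with diffusion, and the 3D Vlasov-Poisson equation with vanishing noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

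\begin{document}
\begin{abstract}
We prove propagation of chaos, without cutoff, for kinetic particle systems with velocity diffusion and potential forces of size $|x|^{-\beta}$, $\beta<1+d/2$, under a virial condition that allows for attraction. The result holds on every time interval on which the mean-field spatial density is bounded. For attractive Riesz forces it covers the whole integrable range in 2D, the range $\beta<5/2$ in 3D, and the whole range without two-body collapse in 4D. We also derive the 3D Vlasov-Poisson equation, repulsive or gravitational, on arbitrarily long time intervals, from point particles whose diffusion coefficient is as small as $N^{-2/9+\e}$. The case of zero noise is not treated.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General overview}
Let $d\ge2$ and $\Dd:=\R^d\times\R^d$. We study $N$ particles $Z_i=(X_i,V_i)\in\Dd$ driven by independent Brownian motions $B_i$,
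\begin{equation}\label{eq:part}
dX_i=V_i\,dt,\qquad dV_i=\frac1N\sum_{j:j\ne i}K(X_i-X_j)\,dt+\sqrt{2\alpha}\,dB_i.
\end{equation}
The question is whether the empirical measure $\mu_N:=\frac1N\sum_i\delta_{Z_i}$ converges to the solution of the Vlasov equation
\begin{equation}\label{eq:vlasov}
\partial_tf+v\cdot\nabla_xf+(K\ast f)\cdot\nabla_vf=\alpha\triangle_vf,\qquad f|_{t=0}=f_\circ,
\end{equation}
where $K\ast f:=K\ast\rho_f$ and $\rho_f:=\int f\,dv$. The model forces are the Riesz kernels $K(x)=\pm x|x|^{-\beta-1}$. They are locally integrable for $\beta<d$, and $\beta=d-1$ is the Coulomb case.

Extending the duality method of~\cite{BDJ}, Duerinckx and Jabin~\cite[Theorem~1.1]{DJ1} proved the limit for arbitrary $K\in L^{2d/(d+2\gamma)}_{\rm loc}$, which for Riesz kernels means $\beta<\frac d2+\gamma$. They need $\gamma<\frac16$ if $\alpha>0$, and $\gamma<\frac15+O(\frac1d)$ if $\alpha=0$. They expect their limiting hierarchy to make sense up to $\gamma=\frac56$ when $\alpha>0$.

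For fixed $\alpha>0$, \emph{repulsive} forces are now well understood. After the work of Bresch, Jabin and Soler~\cite{BJS}, the 3D Coulomb case was treated by Feng and Wang~\cite{FW} (see~\cite{Unif} for uniformity in time), and Riesz forces with $\beta<d$ by Jiang and Wu~\cite{JW1,JW2}. Less is known for \emph{attractive} forces. Nam and Nguyen~\cite{NN} reach $\beta<\frac{d+1}2$, even with vanishing noise, which stops just short of the 3D Coulomb force. Larger exponents are announced in~\cite[Theorem~1.4]{DJ2}, for short times. The table gives the upper bounds on $\beta$ for attractive Riesz forces with $\alpha>0$.

\begin{center}\medskip
\begin{tabular}{l|ccc}
&$d=2$&$d=3$&$d=4$\\\hline
Duerinckx-Jabin~\cite{DJ1}&$7/6$&$5/3$&$13/6$\\
Nam-Nguyen~\cite{NN}&$3/2$&$2$&$5/2$\\
announced in~\cite{DJ2}, short times&$3/2$&$54/25$&$48/17$\\
Theorem~\ref{th:main}&$2$&$5/2$&$3$
\end{tabular}\medskip
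\end{center}

\noindent
The bibliography of~\cite{DJ2} also lists a manuscript on the 3D Coulomb and Newton cases with diffusion, which we have not seen. We claim no priority for $d=3$, $\beta=2$ with fixed $\alpha$.

For $\alpha=0$, He and Lin~\cite{HL1,HL2} have derived the 3D Vlasov-Poisson equation for both signs, for smooth compactly supported data and on a short time interval. A range of sub-Coulomb forces in 3D is treated in~\cite{DJ2}, also for short times. To our knowledge, the 3D Vlasov-Poisson equation had not been derived without cutoff for general data and arbitrary times, even with a noise that vanishes like a power of $N$. Our second result does so with such a noise.

\subsection{Main result 1: mean-field limit with diffusion}
We assume $K=-\nabla W+K_0$, where $K_0$ is bounded and Lipschitz, and where $W\in C^2(\R^d\setminus\{0\})$ is even, vanishes for $|x|\ge1$, and satisfies
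\begin{align}
|\nabla W(x)|&\le C_W|x|^{-\beta}&&\text{for some $1<\beta<1+\tfrac d2$,}\label{eq:H1}\\
sW(x)+x\cdot\nabla W(x)&\le C_W&&\text{for some $0\le s<2$.}\label{eq:H2}
\end{align}
The virial condition~\eqref{eq:H2} holds for repulsive Riesz forces with $s=0$, and for attractive ones with $s=(\beta-1)_+$ provided $\beta<3$. The initial law $F_N^\circ$ is symmetric and, for some probability density $f_\circ$,
\begin{equation}\label{eq:init}
f_\circ(z)\le C_\circ e^{-c_\circ|z|^2},\qquad\sup_N\int_{\Dd^N}\frac{|F_N^\circ|^2}{f_\circ^{\otimes N}}<\infty.
\end{equation}
The second condition is the chaos assumption of~\cite{DJ1}, and it includes independent data.

System~\eqref{eq:part} has a unique strong solution up to a lifetime $T_N$, which is finite only if the minimal interparticle distance degenerates. We write $F_{N,k}(t)$ for the law of $(Z_1,\ldots,Z_k)(t)$ on $\{t<T_N\}$, and $\dist$ for the bounded-Lipschitz distance. A \emph{weak solution} of~\eqref{eq:vlasov} is a narrowly continuous curve of probability measures that solves the equation in the sense of distributions and for which $|K|\ast f$ is bounded.

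\begin{theor}\label{th:main}
Let $\alpha>0$ and assume~\eqref{eq:H1}--\eqref{eq:init}. Let $f$ be a weak solution of~\eqref{eq:vlasov} on $[0,T]$ with $\rho_f\in L^\infty([0,T]\times\R^d)$. Then, for all $\eta>0$,
\begin{equation}\label{eq:concl}
\lim_{N\uparrow\infty}\PP\Big[T_N>T~\text{ and }~\sup_{t\le T}\dist(\mu_N(t),f(t))\le\eta\Big]=1.
\end{equation}
In particular, $F_{N,k}(t)\to f(t)^{\otimes k}$ narrowly for all $k\ge1$ and $t\in[0,T]$.
\end{theor}

In the notation of~\cite{DJ1}, the range~\eqref{eq:H1} is $\gamma<1$. We use neither positivity nor differentiability of $f$.

\subsection{Main result 2: the 3D Vlasov-Poisson equation}

\begin{theor}\label{th:VP}
Let $d=3$ and $K(x)=\pm x|x|^{-3}$, and assume~\eqref{eq:init}. Consider~\eqref{eq:part} with $\alpha=\alpha_N$, where
\[\alpha_N\to0\qquad\text{and}\qquad\alpha_N\ge N^{-\delta}\quad\text{for some $\delta<\tfr29$}.\]
Let $f$ be a weak solution of~\eqref{eq:vlasov} with $\alpha=0$ on $[0,T]$, with $\rho_f\in L^\infty([0,T]\times\R^3)$. Then the conclusions of Theorem~\ref{th:main} hold.
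\end{theor}

For such data, this solution exists for every $T$ and is unique~\cite{LiPe,Loeper}.

\begin{rems}\
\begin{enumerate}[(a)]
\item \emph{Range of exponents:} For $d=2$ we cover all locally integrable Riesz forces. For $d=4$ we reach the exponent $\beta=3$ at which attractive two-body orbits start to collapse. For $d=3$ the attractive range $\frac52\le\beta<3$ remains open. Our proof stops at $\beta=1+\frac d2$, where the closest pair of an independent sample, at distance $N^{-2/d}$, has a potential energy of order one.
\item \emph{What is not proved:} The most desirable statement is Theorem~\ref{th:VP} with $\alpha_N=0$. We do not obtain it, since our main estimate uses the diffusion. The exponent $\frac29$ is not expected to be optimal.
\item \emph{Comparison with~\cite{DJ1}:} That result also covers $\alpha=0$ and singular forces without a potential, so it is not contained in ours. Our normalization $\frac1N$, in place of $\frac1{N-1}$, plays no role.
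\end{enumerate}
\end{rems}

\subsection{A stopped hierarchy with virial weights}
Our starting point is the idea of Lacker~\cite{Lacker} and of Bresch, Jabin and Soler~\cite{BJS} that diffusion absorbs the derivative lost in the BBGKY hierarchy. In~\cite{BJS} this yields $L^q$ bounds on marginals, weighted by the exponential of the energy. Attraction breaks that argument in three places.

First, a tagged particle may be falling onto an untagged one, so that marginals do not have Gaussian tails. We use truncated marginals, in which untagged particles stay away from tagged ones. This is a smooth version of a device from the derivation of the Boltzmann equation~\cite{King,GST}.

Second, the noise acts on the weight at a rate $\sum_i|v_i|^2$, which the energy no longer controls. We recover this quantity by adding the virial $-\sum_ix_i\cdot v_i$ to the weight. The computation is of the same kind as the pseudo-conformal identities in~\cite{IR,Perthame}, and it is where $s<2$ is needed.

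Third, the weight gives no information on tightly bound clusters. We stop the dynamics when a binary or a triple forms, and use the resulting bounds to show that this is unlikely.

We also stop when the long-range part of the force becomes too large. The levels of the hierarchy are then coupled only through a short-range kernel of small norm, which removes any restriction on time.

\section{Stopped dynamics and weights}

\subsection{Preliminaries}
Fix $T$, a solution $f$ as in one of the theorems, and an upper bound $\bar\alpha$ for $\alpha$. By~\eqref{eq:init} and the Cauchy-Schwarz inequality, events of vanishing probability for independent data also have vanishing probability under $F_N^\circ$. We thus assume $F_N^\circ=f_\circ^{\otimes N}$. The convergence of marginals follows from~\eqref{eq:concl} by exchangeability, so we only prove~\eqref{eq:concl}. We write $x_{ij}:=x_i-x_j$, and $N$ is always large.

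Integrating along rays, \eqref{eq:H1} gives $|W|\le C|x|^{1-\beta}$, and~\eqref{eq:H2} gives $W\ge-C|x|^{-s}\log\frac1{|x|}$ for $|x|\le1$. Hence
\begin{equation}\label{eq:Wlow}
W\ge-C|x|^{-s_1},\qquad s_1:=(\beta-1)\wedge(1+\tfrac s2)<2\wedge\tfrac d2.
\end{equation}
Fix $\sigma\in(s_1,2\wedge\frac d2)$ and set
\[b:=N^{-1/\sigma},\qquad\theta_n:=\tfrac\sigma2(d-2+n).\]
The inequalities
\begin{equation}\label{eq:p0}
\beta<\tfrac dp,\quad2\sigma<\tfrac dp,\quad\sigma<\tfrac dp-1,\quad3\sigma<\tfrac{2d}p-1,\quad\theta_{2p}<d,\quad\theta_p<d-p
\end{equation}
hold for $p=1$. We fix $p_0\in(1,2]$ such that they hold for $1\le p\le p_0$. Below, $p\in(1,p_0]$ and $q\ge2$ are conjugate exponents. We also fix $M\ge3\vee\frac1\sigma$ with $M(\frac{d-\theta_{p_0}}{p_0}-1)\ge3$.

Let $\xi$ be smooth and radial, with $\one_{|x|\le1}\le\xi\le\one_{|x|\le2}$. For $0<\ell\le1$, the kernel $K^\ell:=K+\xi(\cdot/\ell)\nabla W$ is bounded and Lipschitz, and
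\begin{equation}\label{eq:short}
|K-K^\ell|\le C|x|^{-\beta}\one_{|x|\le2\ell},\qquad\|K-K^\ell\|_{L^p}\le C\ell^{d/p-\beta}.
\end{equation}

\begin{lem}[Gaussian bound]\label{lem:gauss}
There is $c_1\in(0,c_\circ]$, depending only on $d,T,\bar\alpha,c_\circ$, with the following property. Consider $n$ particles with initial law $f_\circ^{\otimes n}$ and diffusion $\alpha\le\bar\alpha$. Assume that the force on each particle depends only on time and positions, is Lipschitz in the positions, and is bounded by $R$. Then their joint density on $[0,T]$ is at most $C_R^n\prod_ie^{-c_1|z_i|^2}$. If $n=1$ and $\alpha>0$, this also holds for bounded Borel forces.
\end{lem}

\begin{proof}
Given the noise, the flow $\Psi_t$ preserves volume, so the density is $\E[f_\circ^{\otimes n}\circ\Psi_t^{-1}]$. Along each trajectory,
\[|Z_i(t)|^2\le C_T\Big(|Z_i(0)|^2+R^2+\bar\alpha\sup_{[0,T]}|B_i|^2\Big).\]
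It remains to use $f_\circ\le C_\circ e^{-c|z|^2}$, with $c\le c_\circ$ so small that $\E\exp(c\bar\alpha\sup_{[0,T]}|B_i|^2)<\infty$. For a Borel force $E$, let $E^\e$ be its mollification in $x$, and $\rho^\e$ the associated spatial density. By Girsanov's theorem, the relative entropy of the two path laws is $\frac1{4\alpha}\int_0^T\!\int|E^\e-E|^2\rho^\e$. This tends to $0$ by the Gaussian bound on $\rho^\e$, so the bound passes to the limit.
\end{proof}

\subsection{The stopping time}
Set
\[L:=2+\sup_{t\le T}\big\|(|\cdot|^{-\beta}+|\cdot|^{-s_1})\ast\rho_f(t)\big\|_{L^\infty}.\]
The construction involves a radius $r\in[N^{-1/(2\beta)},1]$, a threshold $\Lambda>0$, and a deterministic continuous field $E(t,x)$, Lipschitz in $x$, with $|E|\le\Gamma$. These will be chosen in Sections~\ref{sec:fixed} and~\ref{sec:VP}. \emph{Constants $C,c>0$ may depend on $d,K,f_\circ,T,\bar\alpha,L,\Gamma$, but never on $N,k,p,r,\alpha,\Lambda$.} Define
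\[\varphi(y):=(|y|\vee r)^{-\beta}+(|y|\vee b)^{-s_1},\qquad e_{ij}:=\tfrac14|v_i-v_j|^2+\tfrac1NW(x_{ij}).\]
Two particles are called \emph{close} if $|x_{ij}|\le2b$. Consider the following open conditions, for all $i\ne j$:
\begin{enumerate}[(a)]
\item $|x_{ij}|>N^{-M}$;
\item no particle is close to two others;
\item $e_{ij}>-1$;
\item $\frac1N\sum_{l:l\ne i}\varphi(x_{il})<L$;
\item $|\frac1N\sum_{l:l\ne i}K^r(x_{il})-E(t,x_i)|<\Lambda$.
\end{enumerate}
Let $\Oc_k\subset\Dd^k$ be the set of $k$-particle configurations satisfying (a)--(d), still with the factors $\frac1N$. Any subconfiguration of an element of $\Oc_k$ satisfies (a)--(d) as well.

Set $L_\circ:=1+\||W|\ast f_\circ\|_{L^\infty}$ and
\[\mathcal I_N:=\Big\{\max_i\frac1N\sum_{j:j\ne i}|W(X_{ij}(0))|\le L_\circ\Big\}.\]
Since $\beta-1<\frac d2$, we have $W\in L^m$ for some $m>2$. The Marcinkiewicz-Zygmund inequality, applied conditionally on $X_i(0)$, gives $\PP[\mathcal I_N^c]\le CN^{1-m/2}\to0$.

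On $\mathcal I_N$, let $\tau$ be the first time at which one of (a)--(e) fails, and set $\tau:=0$ on $\mathcal I_N^c$. Let $F(t)$ be the density of $(Z_1,\ldots,Z_N)(t)$ on $\{t<\tau\}$. It is symmetric and vanishes wherever one of (a)--(e) fails. By (a), modifying $W$ in $\{|x|<N^{-M}\}$ into an even $C^2$ function does not affect the dynamics up to $\tau$. Hence $\tau>T$ implies $T_N>T$, and Lemma~\ref{lem:gauss} gives the qualitative bound
\begin{equation}\label{eq:qual}
F(t)\le C_N\prod_{i=1}^Ne^{-c_1|z_i|^2}.
\end{equation}

\subsection{Virial weights}
Set $\omega:=1-\frac s2>0$ and $\lambda(t):=\frac{4(1+T)}\omega+st$. For $\kappa>0$, define
\begin{align*}
Q_t(x,v)&:=\kappa\Big(\frac{\lambda(t)}2|v|^2-x\cdot v+\frac\omega{4(1+t)}|x|^2\Big),\\
\Theta_k&:=\sum_{i\le k}Q_t(z_i)+\frac{\kappa\lambda(t)}N\sum_{i<j\le k}W(x_{ij}),\qquad\Theta_0:=0.
\end{align*}
The form $Q_t$ is positive definite, uniformly on $[0,T]$. We shall use the transport operator
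\[\Tc_k:=\sum_{i\le k}v_i\cdot\nabla_{x_i}+\sum_{i\le k}\Big(a_i-\frac1N\sum_{j\le k,\,j\ne i}\nabla W(x_{ij})\Big)\cdot\nabla_{v_i},\]
where
\[a_i:=E(t,x_i)+\frac1N\sum_{j\le k,\,j\ne i}\big(1-\xi(x_{ij}/r)\big)\nabla W(x_{ij}).\]
It is divergence-free, and (d) gives $|a_i|\le C$ on $\Oc_k$.

\begin{lem}\label{lem:weight}
We can fix $\kappa,c_2>0$ such that $Q_t\le\frac{c_1}2|z|^2$ and the following hold on $[0,T]$.
\begin{enumerate}[(i)]
\item On $\Oc_k$,
\[(\partial_t+\Tc_k)\Theta_k+2\alpha|\nabla_v\Theta_k|^2\le Ck-c\sum_{i\le k}|z_i|^2.\]
\item On $\Oc_{k+1}$, if $|x_{i,k+1}|\ge b$ for all $i\le k$, then $e^{\Theta_k-\Theta_{k+1}}\le Ce^{-c_2|z_{k+1}|^2}$.
\item On $\Oc_{k+2}$, if the last two particles are close, then $e^{\Theta_k-\Theta_{k+2}}\le C\mathfrak m(z_{k+1},z_{k+2})$, where
\[\mathfrak m(z_1,z_2):=\one_{|x_{12}|\le2b}\,\one_{e_{12}>-1}\exp\big(-c_2(|z_1+z_2|^2+e_{12}+1)\big)\le1.\]
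\item For $0\le n\le2p_0$,
\begin{gather*}
\iint\langle v_1\rangle^n\,\mathfrak m\,dv_1dv_2\le Ce^{-c|x_1|^2-c|x_2|^2}\Big(\frac{2b}{|x_{12}|}\Big)^{\theta_n},\\
\iint\langle v_1\rangle^n\,\mathfrak m\,dv_1dz_2\le Cb^de^{-c|x_1|^2}.
\end{gather*}
\end{enumerate}
\end{lem}

\begin{proof}
As $W$ is even and $\lambda'=s$, a direct computation gives
\begin{multline*}
\frac1\kappa(\partial_t+\Tc_k)\Theta_k=\omega\sum_{i\le k}\Big(-|v_i|^2+\frac{x_i\cdot v_i}{2(1+t)}-\frac{|x_i|^2}{4(1+t)^2}\Big)\\
+\frac1N\sum_{i<j\le k}(sW+x\cdot\nabla W)(x_{ij})+\sum_{i\le k}a_i\cdot(\lambda v_i-x_i).
\end{multline*}
The bracket in the first sum is at most $-\frac12|v_i|^2-\frac18(1+t)^{-2}|x_i|^2$. The second term is at most $C_Wk$ by~\eqref{eq:H2}. Since $|\nabla_v\Theta_k|^2=\kappa^2\sum_i|\lambda v_i-x_i|^2$, item~(i) follows for $\kappa$ small.

By~\eqref{eq:Wlow} we have $W(y)\ge-C\varphi(y)$ for $|y|\ge b$, so that (d) yields~(ii).

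For~(iii), let $z,z'$ be the last two particles, $e$ their pair energy, and $(y,u):=z-z'$. By (b), neither is close to any other particle. By (d), their interaction with the first $k$ particles thus contributes at least $-C$. Moreover,
\[Q_t(z)+Q_t(z')+\tfrac{\kappa\lambda}NW(y)\ge\tfrac12Q_t(z+z')+\kappa\big(\lambda e-\tfrac12|y||u|\big).\]
From $|u|^2\le4(e+1)+CN^{-1}|y|^{-s_1}$ and $s_1<2$, we get $|y||u|\le4b\sqrt{e+1}+C$. This proves~(iii).

For~(iv), use the variables $v_1+v_2$ and $u=v_1-v_2$. Set $w:=-W(x_{12})/N$, so that $w\le C(2b/|x_{12}|)^\sigma$. If $w\le2$, the integral in $u$ is bounded by $C$. If $w>2$, polar coordinates with $|u|^2=4(e+w)$ bound it by
\[C\int_{-1}^\infty(e+w)^{\frac{d-2+n}2}\exp(-c_2e)\,de\le Cw^{\frac{d-2+n}2}.\]
This gives the first estimate. The second follows since $\theta_{2p_0}<d$.
\end{proof}

\section{Hierarchical estimates}

Let $\chi:=1-\xi(\cdot/b)$. The truncated marginals of the stopped density are
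\[G_k:=\int_{\Dd^{N-k}}F\,\Pi_k\,dz_{k+1}\ldots dz_N,\qquad\Pi_k:=\prod_{i\le k<j}\chi(x_{ij}).\]
They vanish outside $\Oc_k$. We set $G_k:=0$ for $k>N$.

\begin{prop}\label{prop:hier}
There are constants $C,\e_0>0$ such that, if
\begin{equation}\label{eq:small}
q\Lambda^2\le\Gamma\alpha\qquad\text{and}\qquad q\,r^{2(d/p-\beta)}\le\e_0\alpha,
\end{equation}
then for $N\ge C$, all $1\le k\le N$ and all $t\le T$,
\[\|e^{\Theta_k}G_k(t)\|_{L^q(\Dd^k)}\le C^k.\]
\end{prop}

\begin{proof}
Set $g_k:=e^{\Theta_k}G_k$ and $y_k:=\int g_k^q$. For $n=1,2$, let $\tilde g_{k,n}$ be the $L^q$ norm of $g_{k+n}$ in its last $n$ variables, so that $\int\tilde g_{k,n}^q=y_{k+n}$. Also set
\[\e_r:=r^{d/p-\beta},\qquad\e_N:=Nb^{d/p_0-1},\]
and note that $\e_N\to0$ by~\eqref{eq:p0}. We split the proof into four steps.

\step1{Equation for $G_k$.}
The force on a particle $i\le k$ is the sum of the force appearing in $\Tc_k$ and of
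\[R_i:=\Big(\frac1N\sum_{j:j\ne i}K^r(x_{ij})-E(t,x_i)\Big)+\frac1N\sum_{j>k}(K-K^r)(x_{ij}).\]
Apply It\^o's formula to $\phi(z_1,\ldots,z_k)\Pi_k$ up to time $\tau$, for a test function $\phi\ge0$, and discard the nonnegative contribution of the time $\tau$. We obtain
\begin{equation}\label{eq:sub}
\partial_tG_k+\Tc_kG_k-\alpha\sum_{i\le k}\triangle_{v_i}G_k\le-\sum_{i\le k}\operatorname{div}_{v_i}H_i+S,
\end{equation}
tested against such $\phi$ and integrated between any two times, where
\[H_i:=\int F\,\Pi_kR_i\,dz_{k+1}\ldots dz_N,\qquad S:=\int F\,\Big|\sum_{j=1}^Nv_j\cdot\nabla_{x_j}\Pi_k\Big|\,dz_{k+1}\ldots dz_N.\]

\step2{Proof that}
\vspace{-4mm}
\begin{equation}\label{eq:HS}
e^{\Theta_k}|H_i|\le\Lambda g_k+C\e_r(\tilde g_{k,1}+\tilde g_{k,2}),\qquad e^{\Theta_k}S\le C\e_N\sum_{i\le k}\langle v_i\rangle\,\tilde g_{k,1}.
\end{equation}
The first part of $R_i$ is bounded by (e). In the second part we may take $j=k+1$ by symmetry. If particle $k+1$ is not close to any $l>k+1$, then $\Pi_k=\Pi_{k+1}\prod_{j\le k}\chi(x_{j,k+1})$. Otherwise we may take $l=k+2$, at the cost of a factor $N$, and then $\Pi_k=\Pi_{k+2}$ by (b). Hence
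\begin{multline*}
|H_i|\le\Lambda G_k+\int|K-K^r|(x_{i,k+1})\prod_{j\le k}\chi(x_{j,k+1})\,G_{k+1}\,dz_{k+1}\\
+N\iint|K-K^r|(x_{i,k+1})\,\one_{|x_{k+1,k+2}|\le2b}\,G_{k+2}\,dz_{k+1}dz_{k+2}.
\end{multline*}
Multiply by $e^{\Theta_k}$ and use H\"older's inequality, \eqref{eq:short}, and Lemma~\ref{lem:weight}(ii)--(iv). The two integral terms are bounded by $C\e_r\tilde g_{k,1}$ and $CNb^{d/p}\e_r\tilde g_{k,2}$, and we have $Nb^{d/p}\le1$.

In $S$, a factor $\nabla\chi(x_{i,k+1})$ forces $b\le|x_{i,k+1}|\le2b$. By (b), particle $k+1$ is then close to no other particle, so
\[S\le N\sum_{i\le k}\int|v_i-v_{k+1}|\,|\nabla\chi(x_{i,k+1})|\,G_{k+1}\,dz_{k+1}.\]
H\"older's inequality, Lemma~\ref{lem:weight}(ii), and $\|\nabla\chi\|_{L^p}\le Cb^{d/p-1}$ give the second bound in~\eqref{eq:HS}.

\step3{Energy estimate.}
Write $g=g_k$, $\Theta=\Theta_k$, $h=(e^\Theta H_i)_{i\le k}$, and let $\nabla$ act on all $k$ velocities. We have
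\[e^\Theta\triangle G_k=\triangle g-2\nabla\Theta\cdot\nabla g+(|\nabla\Theta|^2-\triangle\Theta)g.\]
Testing~\eqref{eq:sub} with $e^\Theta g^{q-1}$ therefore gives
\begin{multline*}
\frac1qy_k'\le\int g^q\Big((\partial_t+\Tc_k)\Theta+\alpha|\nabla\Theta|^2-\alpha(1-\tfrac2q)\triangle\Theta\Big)-\alpha(q-1)\int g^{q-2}|\nabla g|^2\\
+(q-1)\int g^{q-2}h\cdot\nabla g+\int g^{q-1}h\cdot\nabla\Theta+\int g^{q-1}e^\Theta S.
\end{multline*}
Since $\triangle\Theta\ge0$ and $q\ge2$, Young's inequality yields
\begin{equation}\label{eq:energy}
\frac1qy_k'\le\int g^q\Big((\partial_t+\Tc_k)\Theta+2\alpha|\nabla\Theta|^2\Big)+\frac q{4\alpha}\int g^{q-2}|h|^2+\int g^{q-1}e^\Theta S,
\end{equation}
in integrated form between any two times.

To justify this computation, modify $W$ in $\{|x|<N^{-M}\}$ as before, so that $\Tc_k$ has Lipschitz coefficients. Mollify~\eqref{eq:sub} in $z$ and compute with the mollified functions. By~\eqref{eq:qual} and $Q_t\le\frac{c_1}2|z|^2$, all integrals in~\eqref{eq:energy} converge as the mollification is removed, and the commutator with $\Tc_k$ tends to $0$ by~\cite[Lemma~II.1]{DL}. The modification of $W$ is not seen in the limit, since $g$ vanishes outside $\Oc_k$.

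\step4{Conclusion.}
For any $A\ge1$, Young's inequality gives
\[g^{q-2}\tilde g_{k,n}^2\le A^{2n}\big(g^q+A^{-nq}\tilde g_{k,n}^q\big),\qquad\langle v_i\rangle g^{q-1}\tilde g_{k,1}\le A\big(\langle v_i\rangle^2g^q+A^{-q}\tilde g_{k,1}^q\big).\]
Insert~\eqref{eq:HS} and Lemma~\ref{lem:weight}(i) into~\eqref{eq:energy}, and use~\eqref{eq:small}. If $\e_0A^4$ and $\e_NA$ are below a small constant, the terms $\langle v_i\rangle^2$ are absorbed by $-c|z_i|^2$, and we get
\[y_k'\le qk\big(C_1y_k+A^{-q}y_{k+1}+A^{-2q}y_{k+2}\big),\]
with $C_1$ independent of $A$ and $\e_0$.

By the definition of $\mathcal I_N$, we have $g_k(0)\le e^{\kappa\lambda(0)L_\circ k}(f_\circ e^{Q_0})^{\otimes k}$. Hence $y_k(0)\le A_0^{kq}$ for some constant $A_0\ge1$. Choose $A=A(t):=A_0e^{(C_1+2)t}$, then $\e_0$ small and $N$ large in terms of $A(T)$. The functions $u_k:=A^{-kq}y_k$ satisfy $u_k(0)\le1$ and
\[u_k'\le qk(-2u_k+u_{k+1}+u_{k+2}).\]
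As $u_{N+1}=u_{N+2}=0$, a downward induction on $k$ gives $u_k\le1$.
\end{proof}

From now on we assume~\eqref{eq:small}. The proposition will only be used through the following consequence.

\begin{lem}\label{lem:mom}
For $m\in\{0,1,2\}$, $1\le k\le N$, $t\le T$, and measurable $\Phi\ge0$ on $(\R^d)^k$,
\[\E\big[\one_{t<\tau}\langle V_1\rangle^m\Phi(X_1,\ldots,X_k)\big]\le C^k\bigg(\int\Phi^p\prod_{i\le k}e^{-c|x_i|^2}\prod_{\{i,j\}\,\rm close}\Big(\frac{2b}{|x_{ij}|}\Big)^{\theta_{mp}}dx\bigg)^{\frac1p},\]
where the integral runs over the positions that satisfy~\emph{(b)}.
\end{lem}

\begin{proof}
Let $J\subset\{1,\ldots,k\}$ be the set of particles that are close to one with index $>k$, and set $n:=|J|$. By (b) their partners are distinct. At the cost of a factor $N^n$, we may label them $k+1,\ldots,k+n$, and then $\Pi_{k+n}=1$. The expectation is thus at most
\[\sum_JN^n\int\langle v_1\rangle^m\,\Phi\,\one_J\,G_{k+n},\]
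where $\one_J$ indicates that the $l$th element of $J$ is close to particle $k+l$ for each $l\le n$.

Apply H\"older's inequality and Proposition~\ref{prop:hier}. A configuration in $\Oc_{k+n}$ splits into isolated particles and close pairs. By Lemma~\ref{lem:weight}(ii)--(iii), the weight $e^{-p\Theta_{k+n}}$ is at most $C^k$ times a product of Gaussians for the former and of factors $\mathfrak m$ for the latter. Integrate the velocities and the $n$ extra positions by Lemma~\ref{lem:weight}(iv). Each extra position contributes $Cb^{d/p}$, which compensates for one factor $N$. Finally, there are $2^k$ sets $J$.
\end{proof}

\section{Removing the stopping conditions}

We first exclude collisions, triples and binaries. Let $\mathcal B_i$ be the event that particle $i$ is close to another one at some time in $[0,\tau\wedge T]$.

\begin{lem}\label{lem:abc}
The probability that one of \emph{(a)}, \emph{(b)}, \emph{(c)} fails at time $\tau\wedge T$ tends to $0$. Moreover, $\PP[\mathcal B_1]\to0$.
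\end{lem}

\begin{proof}
For an absolutely continuous process $\psi\ge0$, we have
\[\PP\Big[\sup_{[0,\tau\wedge T]}\psi\ge1\Big]\le\E[\psi(0)]+\int_0^T\E\big[\one_{t<\tau}|\dot\psi|\big]\,dt.\]
We bound the first term by independence and the second by Lemma~\ref{lem:mom} with $m=1$.
\begin{itemize}
\item For (a), take $\psi=\sum_{i\ne j}\xi(N^MX_{ij})$. The bound is
\[CN^{2-Md}+CN^{2+M-M(d-\theta_p)/p}\le CN^{-1}.\]
\item For (b), take $\psi=\sum\xi(\frac{X_{ij}}{2b})\xi(\frac{X_{il}}{2b})$, summed over distinct $i,j,l$. Under (b), at most one of the three pairs is close, and $\theta_p<d$. The bound is $CN^3b^{2d/p-1}$.
\item For $\mathcal B_1$, take $\psi=\sum_{j\ne1}\xi(\frac{X_{1j}}{2b})$. The bound is $CNb^{d/p-1}$.
\end{itemize}
All these tend to $0$ by~\eqref{eq:p0}.

For (c), let $\zeta\ge0$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-\frac12,\infty)$. By~\eqref{eq:Wlow} and $s_1<\sigma$, the inequality $e_{12}\le-\frac12$ implies $|X_{12}|\le b$. The mutual potential force does not change $e_{12}$. With $U:=V_1-V_2$, It\^o's formula thus gives
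\[de_{12}=\big(\tfrac12U\cdot P+\alpha d\big)\,dt+\sqrt{\alpha/2}\;U\cdot(dB_1-dB_2),\]
where $|P|\le C+\frac1N\sum_{l\ge3}(|\nabla W(X_{1l})|+|\nabla W(X_{2l})|)$. By (a), $\zeta'(e_{12})U$ is bounded up to time $\tau$, so the stochastic integral in $d\zeta(e_{12})$ is a martingale. Hence
\[\E\big[\zeta(e_{12}(\tau\wedge T))\big]\le Cb^d+C\int_0^T\E\Big[\one_{t<\tau}\one_{|X_{12}|\le b}\big(\langle U\rangle^2+|U||\nabla W(X_{13})|\big)\Big]dt.\]
By Lemma~\ref{lem:mom} with $(k,m)=(2,2)$ and $(3,1)$, using $\theta_{2p}<d$ and $\nabla W\in L^p$, this is at most $Cb^{d/p}$. Summing over pairs gives $CN^2b^{d/p}\to0$.
\end{proof}

Next we bound the numbers of neighbors, $n_i(t,\ell):=\sharp\{j\ne i:|X_{ij}(t)|\le\ell\}$.

\begin{lem}\label{lem:count}
With probability tending to $1$, we have for all $i$, all $t\in[0,\tau\wedge T]$ and all $\ell\in[b,1]$,
\[n_i(t,\ell)\le C\big(N\ell^{d/p}+\log^2N\big).\]
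\end{lem}

\begin{proof}
It suffices to treat dyadic $\ell$. Suppose $t<\tau$ and $n_1(t,2\ell)>2m$. By (b), we can select $m$ of these neighbors so that no two among them and particle~$1$ are close. Lemma~\ref{lem:mom} with $k=m+1$ yields
\[\PP\big[t<\tau,\,n_1(t,2\ell)>2m\big]\le\binom NmC^{m+1}\ell^{dm/p}\le C\Big(\frac{C_2N\ell^{d/p}}m\Big)^m.\]
By independence, the same bound holds at $t=0$ without the condition $t<\tau$. For $m:=\lceil3C_2N\ell^{d/p}+\log^2N\rceil$, it is at most $Ce^{-\log^2N}$.

Now let $\psi:=\sum_{j\ne1}\xi(X_{1j}/\ell)$, which lies between $n_1(t,\ell)$ and $n_1(t,2\ell)$. Lemma~\ref{lem:mom} with $(k,m)=(1,2)$ gives $\E[\one_{t<\tau}|\dot\psi|^2]\le CN^2b^{-2}$. By the Cauchy-Schwarz inequality,
\[\PP\Big[\sup_{[0,\tau\wedge T]}\psi\ge2m+1\Big]\le\PP[\psi(0)>2m]+\int_0^T\E\big[\one_{t<\tau}\one_{\psi>2m}|\dot\psi|\big]dt\le\frac{CN}be^{-\frac12\log^2N}.\]
A union bound over $i$ and $\ell$ concludes the proof.
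\end{proof}

Condition (d) is then excluded by weak convergence alone.

\begin{lem}\label{lem:d}
There is a constant $r_0>0$ with the following property. Assume $r\le r_0$ and
\begin{equation}\label{eq:stopconv}
\sup_{t\le\tau\wedge T}\dist(\mu_N(t),f(t))\to0\quad\text{in probability}.
\end{equation}
Then the probability that \emph{(d)} fails at time $\tau\wedge T$ tends to $0$.
\end{lem}

\begin{proof}
Let $\varphi_0(y):=(|y|\vee r_0)^{-\beta}+(|y|\vee r_0)^{-s_1}$, so that $\varphi\le\varphi_0+\varphi\one_{|y|\le r_0}$. As $\varphi_0$ is bounded and Lipschitz, \eqref{eq:stopconv} and the definition of $L$ give $\varphi_0\ast\mu_N\le L-2+o(1)$, uniformly in $x$ and $t\le\tau\wedge T$, in probability. On the event of Lemma~\ref{lem:count}, a dyadic decomposition gives
\[\frac1N\sum_{j:j\ne i}\varphi(X_{ij})\one_{|X_{ij}|\le r_0}\le Cr_0^{d/p_0-\beta}+C\frac{\log^2N}N\big(r^{-\beta}+b^{-s_1}\big).\]
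The last term tends to $0$, since $r\ge N^{-1/(2\beta)}$ and $s_1<\sigma$. It remains to choose $r_0$ so that the first term is at most $1$.
\end{proof}

\section{The mean-field limit with diffusion}\label{sec:fixed}

\subsection{Uniqueness for the limiting equation}
We use the superposition principle of~\cite{BRS} in the following form. A narrowly continuous curve of probability measures that solves a Fokker-Planck equation, with constant diffusion matrix and Borel drift of at most linear growth, is the curve of time marginals of a weak solution of the associated stochastic differential equation.

\begin{lem}\label{lem:unique}
For $\alpha>0$, equation~\eqref{eq:vlasov} has at most one weak solution on any interval $[0,T']$ with $T'\le T$.
\end{lem}

\begin{proof}
Let $f^1,f^2$ be two solutions, with spatial densities $\rho^1,\rho^2$. They are the time marginals of path laws $P^1,P^2$ with bounded forces $K\ast\rho^1$, $K\ast\rho^2$. By Lemma~\ref{lem:gauss}, both densities are bounded. Let $\mathcal H(t)$ be the relative entropy of $P^1$ with respect to $P^2$ on $[0,t]$. Girsanov's theorem and $\nabla W\in L^1$ give
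\[\mathcal H(t)=\frac1{4\alpha}\int_0^t\!\!\int|K\ast(\rho^1-\rho^2)|^2\rho^1\le C'\int_0^t\big(\|\rho^1-\rho^2\|_{L^2}^2+\|\rho^1-\rho^2\|_{L^1}^2\big).\]
For bounded probability densities, both squared norms are controlled by $\|\sqrt{\rho^1}-\sqrt{\rho^2}\|_{L^2}^2$, which is at most $\mathcal H$. Gronwall's inequality yields $\mathcal H=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
Take $p:=p_0$ and $E:=0$. There is $C_K$, depending only on $K$, such that $|K^r|\le C_K(1+\varphi)$ for all $r$. With $\Lambda:=C_K(1+L)$, condition (d) then implies (e). Set $\Gamma:=q\Lambda^2/\alpha$. This determines $\e_0$ and $r_0$, and we finally fix $r\le r_0$, independent of $N$, so small that~\eqref{eq:small} holds.

By Lemmas~\ref{lem:abc} and~\ref{lem:d} and $\PP[\mathcal I_N]\to1$, it suffices to prove~\eqref{eq:stopconv}. Indeed, this gives $\PP[\tau>T]\to1$, and then~\eqref{eq:concl} follows. We split the proof into three steps.

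\step1{Compactness.}
For $0<\ell\le1$, set
\[I_i^\ell:=\int_0^{\tau\wedge T}\frac1N\sum_{j:j\ne i}|K-K^\ell|(X_{ij})\,dt.\]
Applying Lemma~\ref{lem:mom} to $\Phi=|K-K^\ell|(x_{12})\one_{|x_{12}|>2b}$, and recalling Lemma~\ref{lem:abc}, we have
\begin{equation}\label{eq:impulse}
\E\big[\one_{\mathcal B_1^c}I_1^\ell\big]\le C\ell^{d/p-\beta},\qquad\PP[\mathcal B_1]\to0.
\end{equation}
The process $V_1(\cdot\wedge\tau)-V_1(0)$ is the sum of a $\|K^\ell\|_{L^\infty}$-Lipschitz process, a stopped Brownian motion, and a term bounded by $I_1^\ell$. As $\ell$ is arbitrary, \eqref{eq:impulse} shows that the laws of $Z_1(\cdot\wedge\tau)$ are tight on $C([0,T];\Dd)$. By exchangeability, the empirical measures of the stopped trajectories are tight as well~\cite[Proposition~2.2]{Sznitman}. Along a subsequence, $(\mu_N(\cdot\wedge\tau),\tau\wedge T)$ thus converges in law in $C([0,T];\mathcal P(\Dd))\times[0,T]$ to some $(\hat\mu,\hat\tau)$, with $\hat\mu(0)=f_\circ$.

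\step2{The limit has a bounded force.}
Let $t<T$ and $0\le\phi\in C_c(\R^d)$. Expand the $k$th power and apply Lemma~\ref{lem:mom}. Repeated indices and close pairs do not contribute in the limit, so
\[\E\big[\one_{t<\hat\tau}\langle\rho_{\hat\mu(t)},\phi\rangle^k\big]\le\liminf_{N\uparrow\infty}\E\big[\one_{t<\tau}\langle\rho_{\mu_N(t)},\phi\rangle^k\big]\le(C\|\phi\|_{L^p})^k.\]
Letting $k\uparrow\infty$, we get $\langle\rho_{\hat\mu(t)},\phi\rangle\le C\|\phi\|_{L^p}$ almost surely on $\{t<\hat\tau\}$. Using countably many $\phi$ and $t$, and continuity in time, we deduce that almost surely
\[\sup_{t\le\hat\tau}\|\rho_{\hat\mu(t)}\|_{L^q}\le C.\]
By~\eqref{eq:short}, $|K|\ast\hat\mu$ is bounded on $[0,\hat\tau]\times\R^d$, and $K^\ell\ast\hat\mu\to K\ast\hat\mu$ uniformly there as $\ell\downarrow0$.

\step3{Identification.}
Let $\phi\in C_c^\infty(\Dd)$, and set $\mathcal L^\ell_\mu\phi:=v\cdot\nabla_x\phi+(K^\ell\ast\mu)\cdot\nabla_v\phi+\alpha\triangle_v\phi$. For $t\le\tau\wedge T$, It\^o's formula reads
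\[\phi(Z_i(t))-\phi(Z_i(0))-\int_0^t\mathcal L^\ell_{\mu_N}\phi(Z_i)=\mathcal M_i(t)+\mathcal R_i(t),\]
where the $\mathcal M_i$ are orthogonal martingales with bounded quadratic variation, and where $|\mathcal R_i|\le C_\phi(I_i^\ell+\frac1N)$. On $\mathcal B_i$ we use instead the bound $|\mathcal R_i|\le C_{\phi,\ell}+|\mathcal M_i|$, which follows from the identity itself. Averaging over $i$ and using~\eqref{eq:impulse}, we get
\[\limsup_{N\uparrow\infty}\E\sup_{t\le\tau\wedge T}\Big|\langle\mu_N(t)-\mu_N(0),\phi\rangle-\int_0^t\langle\mu_N,\mathcal L^\ell_{\mu_N}\phi\rangle\Big|\le C_\phi\ell^{d/p-\beta}.\]
Since $K^\ell$ is bounded and Lipschitz, this bound passes to $(\hat\mu,\hat\tau)$. Letting $\ell\downarrow0$ and using Step~2, we find that $\hat\mu$ is almost surely a weak solution of~\eqref{eq:vlasov} on $[0,\hat\tau]$. By Lemma~\ref{lem:unique}, it coincides with $f$ there. As the subsequence was arbitrary, \eqref{eq:stopconv} follows.\qed

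\section{Vanishing noise: the 3D Vlasov-Poisson equation}\label{sec:VP}

We now take $d=3$, $\beta=2$, and $W:=\pm|x|^{-1}\xi(2x)$, so that $s_1=1<\sigma<\frac32$. We choose
\begin{equation}\label{eq:choice}
r:=N^{-1/9},\qquad q:=\log N,\qquad\Lambda:=(\alpha_N/\log N)^{1/2}.
\end{equation}
This value of $q$ ensures $\ell^{3/p}\le C\ell^3$ for $N^{-1}\le\ell\le1$. In particular, \eqref{eq:small} holds for large $N$ whenever $\Gamma\ge1$, because $\delta<\frac29$.

Condition (e) is now a quantitative constraint. We verify it by a coupling, with the splitting into good and bad particles familiar from~\cite{HJ} and the second-order Gronwall argument of Lazarovici and Pickl~\cite{LP}. We shall use that $|K^\ell(y)|\le C(\ell+|y|)^{-2}$ and $|\nabla K^\ell(y)|\le C(\ell+|y|)^{-3}$, and consequently
\begin{equation}\label{eq:lip}
|K^\ell(y)-K^\ell(y')|\le C|y-y'|\big((\ell+|y|)^{-3}+(\ell+|y'|)^{-3}\big).
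\end{equation}

\subsection{Independent reference particles}
Let $\bar Z_i$ solve the McKean-Vlasov equation with the Lipschitz kernel $K^r$ and diffusion $\alpha_N$, with the same initial data and Brownian motions as $Z_i$; see~\cite{Sznitman}. Denote by $f^N$ their common law and by $\bar\mu_N$ their empirical measure, and set $E:=K^r\ast f^N$.

\begin{lem}\label{lem:ref}
Uniformly in large $N$, we have on $[0,T]$
\[f^N\le Ce^{-c_1|z|^2},\qquad|E|\le C,\qquad|\nabla E|\le C\log N,\]
with $C$ independent of $\Gamma$. Moreover, with probability tending to $1$, for all $t\le T$ and $x\in\R^3$,
\begin{equation}\label{eq:iid}
|K^r\ast\bar\mu_N-E|\le r,\qquad(r+|\cdot|)^{-3}\ast\bar\mu_N\le C\log N,
\end{equation}
and $\sup_{t\le T}\dist(\bar\mu_N(t),f(t))\to0$ in probability.
\end{lem}

\begin{proof}
Let $t_N$ be the first time at which $\|(|\cdot|\vee r)^{-2}\ast f^N\|_{L^\infty}$ reaches $L$, or $T$ if there is none. On $[0,t_N]$ the field $E$ is bounded by a constant, and Lemma~\ref{lem:gauss} gives the Gaussian bound.

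Since $\rho_f$ is bounded, $K\ast f$ is log-Lipschitz and $f$ is transported by its characteristics. Let $Y_i$ be the characteristic starting from $Z_i(0)$, and set $D(t):=\E\sup_{[0,t]}|\bar Z_1-Y_1|$. For $r\le\ell\le\frac12$, replacing $K^r$ and $K$ by $K^\ell$ changes the two forces by at most $C\ell$. By~\eqref{eq:lip}, applied with the independent pair $(\bar Z_2,Y_2)$, the expected difference of the remaining forces is at most $CD\log\frac1\ell$. Choosing $\ell=(r+D)\wedge\frac12$, we find for $t\le t_N$,
\[D(t)\le C\sqrt{\alpha_N}+C\int_0^t(r+D)\log\Big(e+\frac1{r+D}\Big).\]
Osgood's lemma gives $D(t_N)\to0$. For any fixed $\ell$, we then have on $[0,t_N]$
\[(|\cdot|\vee r)^{-2}\ast f^N\le C\ell+(|\cdot|\vee\ell)^{-2}\ast f^N\le C\ell+L-2+o(1).\]
Taking $\ell$ small shows that $t_N=T$ for large $N$. The bounds on $f^N$, $E$ and $\nabla E$ follow. The convergence of $\bar\mu_N$ follows from $D(T)\to0$ and the law of large numbers for the trajectories $Y_i$.

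For~\eqref{eq:iid}, let $\psi$ be $K^r$ or $(r+|\cdot|)^{-3}$. At each point $(t,x)$, Hoeffding's inequality gives
\[|\psi\ast(\bar\mu_N-f^N)|\le\|\psi\|_{L^\infty}N^{-1/2}\log N\]
except with probability $Ce^{-c\log^2N}$. The right-hand side is $O(r^{5/2}\log N)$ in the first case and $O(r^{3/2}\log N)$ in the second. With probability tending to $1$, all $|\bar Z_i|$ stay below $\sqrt N$. Then $\psi\ast(\bar\mu_N-f^N)$ is $N^C$-Lipschitz in $(t,x)$, and is $O(N^{-2})$ for $|x|\ge N$. A union bound over a grid of polynomial size concludes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{th:VP}}
Define $\tau$ with the parameters~\eqref{eq:choice} and the above field $E$, and let $\Gamma\ge1$ be a uniform bound for $|E|$. We split the proof into two steps.

\step1{Short-range forces.}
Call particle $i$ \emph{bad} if
\[\int_0^{\tau\wedge T}\frac1N\sum_{j:j\ne i}|X_{ij}|^{-2}\one_{|X_{ij}|\le r^4}\,dt>r,\]
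and \emph{good} otherwise. We have $b\le r^4$ and $\theta_0=\frac\sigma2<\frac34$. By Lemma~\ref{lem:mom} with $(k,m)=(2,0)$, the expectation of this integral is thus at most $Cr^4$. By Markov's inequality, with probability tending to $1$, there are at most $Nr^3\log N$ bad particles. We work on the intersection of this event with those of Lemmas~\ref{lem:count} and~\ref{lem:ref}.

Recalling $N=r^{-9}$, Lemma~\ref{lem:count} and a dyadic decomposition give, for all $i$ and $t\le\tau\wedge T$,
\begin{gather}
\frac1N\sum_{j:j\ne i}|X_{ij}|^{-2}\one_{r^4<|X_{ij}|\le2r}\le C\Big(r+\frac{\log^2N}{Nr^8}\Big)\le Cr\log^2N,\nonumber\\
\frac1N\sum_{j:j\ne i}(r+|X_{ij}|)^{-3}\le C\log N.\label{eq:logsum}
\end{gather}
In particular, the kernel $K-K^r$ gives each good particle a total impulse of at most $Cr\log^2N$.

\step2{Conclusion.}
For $t\le\tau\wedge T$, set
\[\Delta(t):=\max_{i\,\rm good}|X_i-\bar X_i|,\qquad\Lambda_N(t):=\max_{1\le i\le N}\Big|\frac1N\sum_{j:j\ne i}K^r(X_{ij})-E(t,X_i)\Big|.\]
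To estimate $\Lambda_N$, compare $K^r(X_i-X_j)$ with $K^r(X_i-\bar X_j)$. For good $j\ne i$, use~\eqref{eq:lip}, \eqref{eq:iid} and~\eqref{eq:logsum}. For bad $j$ and for $j=i$, use $|K^r|\le Cr^{-2}$. Together with the first bound in~\eqref{eq:iid}, this gives
\begin{equation}\label{eq:field}
\Lambda_N\le C\Delta\log N+Cr^{-2}\big(r^3\log N+N^{-1}\big)+r\le C(\Delta+r)\log N.
\end{equation}
The noise cancels in $V_i-\bar V_i$. By Step~1, \eqref{eq:field}, and $|\nabla E|\le C\log N$, each good particle satisfies
\[|V_i(t)-\bar V_i(t)|\le Cr\log^2N+C\log N\int_0^t\Delta.\]
Integrating once more and applying Gronwall's inequality, we obtain
\[\Delta(t)\le Cr\log^2N\,\cosh\big(CT\sqrt{\log N}\big)=N^{-1/9+o(1)}.\]
Therefore $\Lambda_N\le N^{-1/9+o(1)}$ on $[0,\tau\wedge T]$. Since $\delta<\frac29$, this is smaller than $\Lambda$ for large $N$, so (e) holds at time $\tau\wedge T$.

We have also shown that all but $o(N)$ particles stay within $N^{-1/9+o(1)}$ of $\bar Z_i$ on $[0,\tau\wedge T]$. Together with Lemma~\ref{lem:ref}, this proves~\eqref{eq:stopconv}. Lemmas~\ref{lem:abc} and~\ref{lem:d} now give $\PP[\tau>T]\to1$, and~\eqref{eq:concl} follows.\qed

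\end{document}
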